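# Hydrodynamic behaviour of arbitrary finite-entropy solutions of the Boltzmann equation: a global-in-time approach, uniform in the Knudsen number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boltzmann equation in $\mathbb R^3$, for hard spheres or cutoff hard potentials, and any renormalized solution whose entropy $H$ relative to a Maxwellian is finite. No smallness, regularity, pointwise bound or small parameter is assumed. We prove that a bounded renormalization of the fluctuation follows the linearized Navier–Stokes–Fourier system: the squared $L^2$ error, averaged over $[0,T]$, is at most $C(H+H^2)T^{-1/2}$. This estimate is uniform in the Knudsen number under the diffusive scaling, which also shows that its exponent is optimal. We deduce that every such solution converges to the Maxwellian, globally in space, with rates for integrable perturbations. This is the kinetic counterpart of Leray's decay problem. We also deduce that the incompressible limit of renormalized solutions holds on the whole time half-line.

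## 1. Introduction

### 1.1. From finite-entropy solutions to the Navier–Stokes–Fourier system

Consider a gas filling the whole space,
$$\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_{\rm in},\qquad x,v\in\mathbb R^3,\tag{1.1}$$
which at infinity is in the equilibrium $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. The collision operator is
$$Q(F,F)=\iint B\,(F'F'_*-FF_*)\,d\sigma\,dv_*,\qquad v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .$$

Fluid equations are usually obtained by introducing a small Knudsen number $\varepsilon$. The function $F^\varepsilon(t,x,v)=F(t/\varepsilon^2,x/\varepsilon,v)$ solves
$$\varepsilon\partial_tF^\varepsilon+v\cdot\nabla_xF^\varepsilon=\varepsilon^{-1}Q(F^\varepsilon,F^\varepsilon),\tag{1.2}$$
and fluctuations of size $\varepsilon$ are governed in the limit by
$$\partial_tu+u\cdot\nabla u+\nabla p=\kappa_{\rm inc}\Delta u,\qquad \nabla\cdot u=0,\qquad \partial_t\theta+u\cdot\nabla\theta=\kappa_{\rm Bou}\Delta\theta .\tag{1.3}$$

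Gervais and Lods [GL] explained the universality of (1.3) for collision operators with a spectral gap. Their data have Sobolev regularity, $\varepsilon$ is small in terms of the data, and the convergence holds while the fluid solution stays regular. They also leave aside the trend to equilibrium in the whole space.

Here we ask whether fluid behaviour needs any preparation at all. Given an arbitrary disturbance of finite entropy, which may contain vacuum, large densities and high Mach numbers, does the gas end up obeying fluid equations and returning to equilibrium?

### 1.2. Literature review

**Near equilibrium.** Decay in the whole space goes back to Ukai [U] and Nishida–Imai [NI], following the spectral analysis of Ellis–Pinsky [EP]. Kawashima, Matsumura and Nishida [KMN] showed that small smooth solutions of (1.1) are asymptotic, as $t\to\infty$, to solutions of the compressible Navier–Stokes equations. This is the result closest in aim to ours. The strong limit to (1.3) is treated in [BU, GT, GL]. Large amplitudes are allowed in [DHWY], provided the relative entropy and an integral norm are small.

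**Large data.** Renormalized solutions were constructed by DiPerna–Lions [DL], and by Lions [L1] with a Maxwellian at infinity. The program of Bardos–Golse–Levermore [BGL] led to the Stokes–Fourier limit [GoL] and to the limit (1.3), proved by Golse–Saint-Raymond [GS1, GS3] and extended in [LM]. These are compactness theorems, local in time.

The large-time results for renormalized solutions in [De, L2] also rest on compactness and give no rate. The rates of Desvillettes–Villani [DV] concern bounded domains and assume uniform regularity and lower bounds; see [GMM], and [Lee] for a recent approach at low regularity. Non-uniqueness of renormalized solutions on the torus has been announced in [OA], so it is desirable to have statements valid for all of them.

**The fluid side.** Leray [Le] asked whether the energy of his weak solutions tends to zero. This was answered by Kato [K] and Masuda [Ma]. Schonbek [S] and Wiegner [W] obtained rates, and Wiegner showed that the solution follows the heat flow up to $o(t^{-1/4})$ in $L^2(\mathbb R^3)$. We know of no analogue of these theorems for large solutions of (1.1).

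### 1.3. Objectives of the paper

We prove three statements for all renormalized solutions:

**(I)** a quantitative fluid approximation, whose constant depends only on the collision kernel;

**(II)** convergence to equilibrium in a norm which is global in space;

**(III)** uniformity in the Knudsen number, and hence a hydrodynamic limit valid up to $t=\infty$.

### 1.4. Notations

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $B$. For functions of velocity we set
$$\langle\phi\rangle=\int\phi M\,dv,\qquad |\phi|_2^2=\langle|\phi|^2\rangle,\qquad [\phi]=\phi'+\phi'_*-\phi-\phi_*,\qquad \langle\!\langle\Phi\rangle\!\rangle=\iiint\Phi\,BMM_*\,d\sigma\,dv\,dv_* .$$
The measure defining $\langle\!\langle\cdot\rangle\!\rangle$ is invariant under exchange of the particles and under exchange of pre- and post-collisional velocities.

The norm of $L^2(dx)$ or $L^2(M\,dx\,dv)$ is $\|\cdot\|$. A hat denotes the Fourier transform in $x$. The projections on $\{|\xi|\le k\}$ and $\{|\xi|>k\}$ are $P_{\le k}$ and $P_{>k}$.

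The collision invariants have the orthonormal basis $\zeta=(1,v,(|v|^2-3)/\sqrt6)$, and $\phi^\perp=\phi-\langle\zeta\phi\rangle\cdot\zeta$.

### 1.5. Assumptions

We assume that $B=|v-v_*|^\gamma b(\cos\vartheta)$, where $0\le\gamma\le1$ and $b$ is bounded above and below by positive constants. This includes hard spheres. Define
$$\nu=\iint BM_*\,d\sigma dv_*,\qquad \mathcal L\phi=-\iint[\phi]BM_*\,d\sigma dv_*,\qquad \mathcal K\phi=\iint(\phi_*+\phi'+\phi'_*)BM_*\,d\sigma dv_* .$$
We use the following classical facts (see Appendix A).

- **(L1)** $\nu\approx(1+|v|)^\gamma$ and $B\lesssim\nu(v)\nu(v_*)$.
- **(L2)** $\mathcal K$ is compact on $L^2(M\,dv)$.
- **(L3)** $\mathcal L$ is self-adjoint, its kernel is spanned by $\zeta$, and $\langle\nu|\phi^\perp|^2\rangle\lesssim\langle\!\langle[\phi]^2\rangle\!\rangle=4\langle\phi\mathcal L\phi\rangle$.
- **(L4)** The functions $\varphi_j=\mathcal L^{-1}(v_j\zeta)^\perp$, chosen orthogonal to $\zeta$, have at most polynomial growth.

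For $G=F/M$, the entropy density and the entropy production are
$$\mathfrak h=\langle G\log G-G+1\rangle,\qquad D=\frac14\Big\langle\!\!\Big\langle(G'G'_*-GG_*)\log\frac{G'G'_*}{GG_*}\Big\rangle\!\!\Big\rangle,\qquad \mathcal D(t)=\int D\,dx .$$

**Definition 1.1.** A *renormalized solution* is a nonnegative $F\in C([0,\infty);L^1_{\rm loc})$ such that $Q(F,F)/(1+G)\in L^1_{\rm loc}$,
$$(\partial_t+v\cdot\nabla_x)\log(1+G)=\frac{Q(F,F)}{M(1+G)}$$
in distributions, and, for every $t\ge0$,
$$\int\mathfrak h(t,x)\,dx+\int_0^t\mathcal D(s)\,ds\le H:=\int\mathfrak h(0,x)\,dx<\infty .\tag{1.4}$$

Such solutions exist for every datum with $H<\infty$; see [L1] and [GS3, Section 2].

### 1.6. Main results

We measure the fluctuation by the truncated logarithm
$$g=\max\{-1,\min\{1,\log G\}\},\qquad W=\langle\zeta g\rangle .$$
Thus $|g|\approx\min\{1,|G-1|\}$, and $g=G-1$ to first order.

Let $g_{\rm NSF}=\varrho+u\cdot v+\theta\frac{|v|^2-3}2=W_{\rm NSF}\cdot\zeta$, where $(\varrho,u,\theta)$ solves the linearized Navier–Stokes–Fourier system
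$$\begin{cases}\partial_t\varrho+\nabla\cdot u=0,\\ \partial_tu+\nabla(\varrho+\theta)=\kappa_{\rm inc}\big(\Delta u+\tfrac13\nabla\nabla\cdot u\big),\\ \partial_t\theta+\tfrac23\nabla\cdot u=\tfrac53\kappa_{\rm Bou}\Delta\theta,\end{cases}\qquad W_{\rm NSF}(0)=W(0).\tag{1.5}$$
The positive coefficients are the usual ones, recalled in Appendix B.

**Theorem 1.2 (Fluid approximation theorem).** *There is $C$, depending only on $B$, such that every renormalized solution satisfies, for every $T>0$,*
$$\frac1T\int_0^T\|g(t)-g_{\rm NSF}(t)\|^2\,dt\le C\,\frac{H+H^2}{\sqrt T}.\tag{1.6}$$

The trivial bound for the left side is $CH$. So, for large $H$, linear hydrodynamics takes over after a time of order $H^2$, whatever the initial disturbance.

**Theorem 1.3 (Relaxation theorem).** *Let $F$ be a renormalized solution.*

***(1) Convergence.*** *As $t\to\infty$,*
$$\|g(t)\|\to0\qquad\text{and}\qquad\iint\big(\sqrt{F(t)}-\sqrt M\big)^2dx\,dv\to0 .$$

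***(2) Rates.*** *If $F_{\rm in}-M\in L^1(\mathbb R^6)$, set $A=H+H^2+\|F_{\rm in}-M\|_{L^1}^{4/3}$. Then, for $T\ge2$,*
$$\frac1T\int_0^T\|g\|^2dt\lesssim\frac A{\sqrt T},\qquad \frac1T\int_0^T\!\!\iint\big(\sqrt F-\sqrt M\big)^2dx\,dv\,dt\lesssim\frac H{\log T}+\frac A{T^{1/4}} .$$

For a solution $F^\varepsilon$ of (1.2), define $g^\varepsilon(t,x,v)=\varepsilon^{-1}g(t/\varepsilon^2,x/\varepsilon,v)$, and define $g^\varepsilon_{\rm NSF}$ in the same way.

**Theorem 1.4 (Hydrodynamic limit on the time half-line).** *Let $0<\varepsilon\le1$, and let $F^\varepsilon$ be renormalized solutions of (1.2) with initial relative entropy at most $E\varepsilon^2$.*

***(1) Uniform estimate.*** *For every $T>0$,*
$$\int_0^T\|g^\varepsilon-g^\varepsilon_{\rm NSF}\|^2dt\lesssim(E^2+\varepsilon E)\sqrt T .\tag{1.7}$$

***(2) Convergence.*** *Fix $E$, take the solutions in the class of [GS3], and let $\varepsilon\to0$. Along a subsequence there is a global weak solution $(u,\theta)$ of (1.3) such that, for every ball $\mathcal O$ and every $\alpha>\frac12$,*
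$$\sup_{T\ge1}\frac1{T^\alpha}\int_0^T\!\!\int_{\mathcal O}\Big|g^\varepsilon-u\cdot v-\theta\,\frac{|v|^2-5}2\Big|_2^2dx\,dt\longrightarrow0 .$$

In part (2), the identification of the limit is the theorem of Golse and Saint-Raymond. What we add is the control of large times. When $E\to0$, (1.7) is a Stokes–Fourier limit for ill-prepared data, strong in the whole space, with relative squared error $O(E+\varepsilon)$ on bounded time intervals.

**Remark 1.5 (Optimality).** Estimate (1.6) fails if $\sqrt T$ is replaced by $T^\beta$ with $\beta>\frac12$. Indeed, the left side of (1.7) would then be $O(\varepsilon^{2\beta-1})$. Take $F^\varepsilon_{\rm in}=M(v-\varepsilon u_0(x))$ with $u_0\in C_c^\infty$ divergence free. The limit velocity would solve both (1.3) and the heat equation, which is impossible unless $u_0\cdot\nabla u_0$ is a gradient.

**Remark 1.6 (What is not proved).** We do not prove that the relative entropy itself tends to zero, and our rates hold in time average. The proof does not exclude that entropy stays stored in increasingly dense clusters of vanishing mass. Heuristically, such clusters are the reason for truncating $g$ and for the logarithm in Theorem 1.3. Unlike [GL], we treat only cutoff Boltzmann operators.

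### 1.7. Outline of the paper

Section 2 describes the method. Section 3 contains the estimates which are local in $(t,x)$. Sections 4 and 5 treat high and low frequencies. Section 6 proves the theorems.

## 2. Detailed description of the proof

As in [GL], we separate the hydrodynamic frequencies, where the solution is compared with a fluid semigroup, from the rest. Since the solution may be arbitrarily far from $M$, the nonlinear term cannot be treated as a perturbation. Three observations replace smallness.

1. Where $g$ is not truncated, it equals $\log G$, so the entropy production controls $[g]$ directly. Truncation is subadditive. Together with the compactness of $\mathcal K$, this gives a reverse Hölder inequality in $v$ which holds for *every* local state (Lemma 3.2).

2. This inequality allows the remainder in a velocity averaging estimate for $|g|^3$ to be absorbed. The region where the gas is far from $M$ is therefore quantitatively small (Proposition 4.2).

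3. The main defect in the conservation laws for $g$ is bounded by $\sqrt{D\mathfrak h}\in L^2_tL^1_x$. This is the integrability of $u\cdot\nabla u$ for Leray solutions, so the Fourier argument of [K, S, W] applies. Large velocities are cut off at a level depending on the frequency, which avoids a logarithmic loss.

Velocity averaging is due to Golse, Lions, Perthame and Sentis [GLPS]. The analysis of conservation defects, and the use of the gain term to obtain integrability in $v$, come from [BGL, L2, GoL, GS1, GS3, LM].

## 3. Local estimates for the collision operator

Fix a renormalized solution. The estimates of this section hold for almost every $(t,x)$. Put
$$q=\sqrt{G'G'_*}-\sqrt{GG_*},\qquad d(v)=\iint q^2BM_*\,d\sigma\,dv_* .$$
The inequality $(r-s)\log(r/s)\ge4(\sqrt r-\sqrt s)^2$ gives $\langle d\rangle=\langle\!\langle q^2\rangle\!\rangle\le D$. From $g^2\lesssim G\log G-G+1$ and Young's inequality $\nu G\le G\log G-G+e^\nu$, we obtain
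$$|W|^2\le\langle g^2\rangle\lesssim\mathfrak h,\qquad\langle\nu G\rangle\lesssim1+\mathfrak h .\tag{3.1}$$

Call a velocity *saturated* if $|g|=1$ there. Let $\Sigma$ be the set of collisions $(v,v_*,\sigma)$ in which at least one of $v,v_*,v',v'_*$ is saturated. Outside $\Sigma$,
$$[g]=\log\frac{G'G'_*}{GG_*},\qquad |[g]|\lesssim|q| .\tag{3.2}$$

By Definition 1.1, $\log(1+G)$ is absolutely continuous along almost every free trajectory. Since $g$ is a Lipschitz function of it, the chain rule gives
$$(\partial_t+v\cdot\nabla_x)g=S:=\frac{\mathbf 1_{|g|<1}}G\iint(G'G'_*-GG_*)BM_*\,d\sigma\,dv_* .\tag{3.3}$$
Because $G'G'_*-GG_*=q^2+2q\sqrt{GG_*}$, we have
$$\mathbf 1_{|g|<1}\,G^{-1}|G'G'_*-GG_*|\lesssim q^2+|q|\sqrt{G_*}.\tag{3.4}$$

**Lemma 3.1 (The source term).** *There are $S_1,S_2\ge0$ such that*
$$|S|\lesssim S_1+S_2,\qquad\langle S_1\rangle\lesssim D+\sqrt{D\mathfrak h},\qquad\langle\nu^{-1}S_2^2\rangle\le D .$$

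*Proof.* By (L1) and (3.1), $\iint G_*BM_*\,d\sigma\,dv_*\lesssim\nu(1+\mathfrak h)$. Apply the Cauchy–Schwarz inequality to (3.4), and take $S_1=d+\sqrt{\nu d\,\mathfrak h}$ and $S_2=\sqrt{\nu d}$. ∎

**Lemma 3.2 (Reverse Hölder inequality).** *There is $V_0$, depending only on $B$, such that $a:=\langle|g|^3\mathbf 1_{|v|\le V_0}\rangle$ satisfies*
$$\langle\nu g^6\rangle+\langle\!\langle\mathbf 1_\Sigma\rangle\!\rangle+\langle\!\langle[g]^2\rangle\!\rangle+\langle\nu|g^\perp|^2\rangle\lesssim a^2+D .\tag{3.5}$$
*Moreover $a^2\le a\lesssim\mathfrak h$ and $\langle\nu g^2\rangle\lesssim\mathfrak h+D$.*

*Proof.* *Step 1: A pointwise inequality.* We claim that
$$|g|\le|g_*|+|g'|+|g'_*|+C\min\{1,|q|\}.\tag{3.6}$$
Since $|g|\le1$, this is clear if one of $v_*,v',v'_*$ is saturated, or if $|q|\ge1/(2e)$. In the remaining case $\sqrt{G'G'_*}\ge1/e$ and $\sqrt{GG_*}\ge1/(2e)$. Hence
$$|\log G+g_*-g'-g'_*|\lesssim|q|,$$
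and (3.6) follows from $|g|\le|\log G|$.

*Step 2: Absorption.* Let $h=|g|^3$. Cube (3.6) and integrate against $BM_*\,d\sigma\,dv_*$. This gives $\nu h\lesssim\mathcal Kh+\sqrt{\nu d}$. In the norm $|\cdot|_\nu$ of $L^2(\nu M\,dv)$, we deduce
$$|h|_\nu\lesssim|\nu^{-1}\mathcal Kh|_\nu+\sqrt D .\tag{3.7}$$
By (L1) and (L2), $\nu^{-1}\mathcal K$ is compact on this space. So for each $\eta>0$ there is $n$ such that, for all $\phi$,
$$|\nu^{-1}\mathcal K\phi|_\nu\le\eta|\phi|_\nu+n\langle|\phi|\mathbf 1_{|v|\le n}\rangle .$$
Otherwise there would be unit vectors $\phi_n$ converging weakly to zero with $|\nu^{-1}\mathcal K\phi_n|_\nu>\eta$, contradicting compactness. As $|h|_\nu$ is finite, a small $\eta$ in (3.7) gives $\langle\nu g^6\rangle\lesssim a^2+D$.

*Step 3: The other bounds.* By symmetry, $\langle\!\langle\mathbf 1_\Sigma\rangle\!\rangle\le4\langle\nu g^6\rangle$. By (3.2), $[g]^2\lesssim q^2+\mathbf 1_\Sigma$. Then (L3) completes the proof of (3.5). Finally, $a\le\langle g^2\rangle\le1$ and $\langle\nu g^2\rangle\lesssim|W|^2+\langle\nu|g^\perp|^2\rangle$. ∎

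From now on we write
$$y(t)=\|a(t)\|^2 .$$
By (1.4) and Lemma 3.2,
$$\|g(t)\|^2+y(t)\lesssim H,\qquad \iint g^6M\,dx\,dv+\|g^\perp\|^2\lesssim y+\mathcal D .\tag{3.8}$$

**Lemma 3.3 (Defects in the moment equations).** *Let $V\ge1$, $\chi=\mathbf 1_{|v|\le V}$, and*
$$\mathcal E=\sqrt{D\mathfrak h}+e^{CV}\big(D+a\sqrt D\big)+e^{-V^2/8}\sqrt D ,$$
*with $C$ large enough. Then*
$$|\langle\chi\zeta S\rangle|\lesssim\mathcal E,\qquad|\langle\chi\varphi_j(S+\mathcal Lg)\rangle|\lesssim\mathcal E+e^{CV}a^2+e^{-V^2/8}a .\tag{3.9}$$

*Proof.* Let $\psi$ be a component of $\zeta$ or of $\varphi_j$. It has polynomial growth, by (L4). Let $\Gamma$ be the set of collisions outside $\Sigma$ with $|v|^2+|v_*|^2\le V^2$. This set has both collisional symmetries, and $\chi=1$ on it. We first prove that
$$\big|\langle\chi\psi S\rangle-\langle\!\langle\psi[g]\mathbf 1_\Gamma\rangle\!\rangle\big|\lesssim\mathcal E .\tag{3.10}$$

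*Step 1: Collisions in $\Gamma$.* By (3.2),
$$G^{-1}(G'G'_*-GG_*)=e^{g_*}(e^{[g]}-1)=[g]+O\big(|g_*||q|+q^2\big).$$
By (L1) and Lemma 3.2, $\langle\!\langle\psi^2g_*^2\rangle\!\rangle\lesssim\langle\nu g^2\rangle\lesssim\mathfrak h+D$. The error therefore contributes $O(\sqrt{D\mathfrak h}+e^{CV}D)$.

*Step 2: Collisions outside $\Gamma$.* By (3.4), their contribution is at most a constant times
$$e^{CV}D+\sqrt D\,\langle\!\langle\psi^2G_*\mathbf 1_{\Gamma^c}\rangle\!\rangle^{1/2}.$$
Where $\log G>1+\nu$, we have $\nu G\le G\log G-G+1$. So the region $\log G_*>1+\nu(v_*)$ contributes $O(\mathfrak h)$ to the double bracket.

Elsewhere $G_*\le e^{1+\nu(v_*)}$. The region $|v|^2+|v_*|^2>V^2$ then contributes $O(e^{-V^2/4})$. What remains lies in $\Sigma$ and has $|v|,|v_*|\le V$, so by (3.5) it contributes $O(e^{CV}(a^2+D))$. This proves (3.10).

*Step 3: Conclusion.* By symmetry, $\langle\!\langle\zeta[g]\mathbf 1_\Gamma\rangle\!\rangle=-\frac14\langle\!\langle[\zeta][g]\mathbf 1_\Gamma\rangle\!\rangle=0$. This gives the first estimate in (3.9).

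For the second, note that $\langle\chi\psi\mathcal Lg\rangle=-\langle\!\langle\chi\psi[g]\rangle\!\rangle$. Splitting $\Gamma^c$ as in Step 2 and using (3.5),
$$|\langle\!\langle\chi\psi[g]\mathbf 1_{\Gamma^c}\rangle\!\rangle|\lesssim e^{CV}\langle\!\langle\mathbf 1_\Sigma\rangle\!\rangle+e^{-V^2/8}\langle\!\langle[g]^2\rangle\!\rangle^{1/2}\lesssim e^{CV}(a^2+D)+e^{-V^2/8}(a+\sqrt D).$$
Together with (3.10), this gives the second estimate. ∎

## 4. The kinetic part and the high frequencies

Let $I=[t_0,t_0+T]\subset[0,\infty)$ and $0<k\le1$. Set
$$\mathfrak d=\int_I\mathcal D\,dt\le H,\qquad \mathcal R=\frac Hk+\frac{\mathfrak d}{k^2}+\mathfrak dH+\sqrt{\mathfrak dHT}.$$

**Lemma 4.1 (Velocity averaging).** *Let $h=g$ or $h=|g|^3$, let $\psi(v)$ be bounded with compact support, and let $0<\eta<1$. Then*
$$\int_I\|P_{>k}\langle\psi h\rangle\|^2dt\le C_\psi\,\eta\int_I\|P_{>k}h\|^2dt+C_{\psi,\eta}\mathcal R .$$

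*Proof.* By (3.3) and Lemma 3.1, $(\partial_t+v\cdot\nabla_x)h=s_1+s_2$ with $|s_i|\lesssim S_i$. In particular,
$$\int\langle|s_1|\rangle\,dx\lesssim\mathcal D+\sqrt{H\mathcal D}.\tag{4.1}$$
For any $\lambda=\lambda(\xi)>0$, Duhamel's formula reads
$$\hat h(t)=e^{-(\lambda+iv\cdot\xi)(t-t_0)}\hat h(t_0)+\int_{t_0}^te^{-(\lambda+iv\cdot\xi)(t-s)}\big(\lambda\hat h+\hat s_1+\hat s_2\big)(s)\,ds .$$
We choose $\lambda=\eta|\xi|$ or $\lambda=\eta$, according to the frequency. Multiply by $\psi$ and average in $v$. Since
$$\Big\langle\frac{\lambda^2}{\lambda^2+(\tau+v\cdot\xi)^2}\Big\rangle\lesssim\frac\lambda{|\xi|}\qquad(\tau\in\mathbb R),$$
Plancherel's theorem in time shows that the term $\lambda\hat h$ contributes at most $C_\psi\lambda|\xi|^{-1}\int_I|\hat h|_2^2\,dt$ to the squared $L^2(I)$ norm. The initial term and $s_2$ contribute at most
$$C_\psi\Big(\lambda^{-1}|\hat h(t_0)|_2^2+\lambda^{-2}\int_I\langle\nu^{-1}|\hat s_2|^2\rangle\,dt\Big).$$

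Let $\omega(\xi)\in[0,1]$ be smooth and even, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Decompose the symbol of $P_{>k}$ as $\omega\mathbf 1_{|\xi|>k}+(1-\omega)$.

*Step 1: The symbol $\omega\mathbf 1_{|\xi|>k}$.* Take $\lambda=\eta|\xi|$. After integration in $\xi$, the terms above are bounded by
$$C_\psi\eta\int_I\|P_{>k}h\|^2dt+C_{\psi,\eta}\Big(\frac Hk+\frac{\mathfrak d}{k^2}\Big).$$
By (4.1) and Young's convolution inequality, $s_1$ contributes at most
$$C_\psi\int_{|\xi|\le2}\Big(\frac{\mathfrak d^2}\lambda+\frac{\mathfrak dH}{\lambda^2}\Big)d\xi\le C_{\psi,\eta}\,\mathfrak dH .$$

*Step 2: The symbol $1-\omega$.* Take $\lambda=\eta$. The multiplier $1-\omega$ is bounded on $L^1$ and $L^\infty$. Its action on $\langle\psi h\rangle$ is thus a function $f$ with $|f|\le C_\psi$. Write $f=f_1+f_2$, where $f_1$ is the contribution of $s_1$. The bounds above, and (4.1) used in physical space, give
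$$\|f_2\|^2_{L^2(I\times\mathbb R^3)}\le C_\psi\eta\int_I\|P_{>k}h\|^2dt+C_{\psi,\eta}(H+\mathfrak d),\qquad \|f_1\|_{L^1(I\times\mathbb R^3)}\le C_{\psi,\eta}\big(\mathfrak d+\sqrt{\mathfrak dHT}\big).$$
From $f^2=ff_1+ff_2$ we obtain $\|f\|_{L^2}^2\le\|f_2\|_{L^2}^2+2\|f\|_{L^\infty}\|f_1\|_{L^1}$. This proves the lemma. ∎

**Proposition 4.2 (Control of the non-hydrodynamic part).** *We have*
$$\int_I\big(y+\|g^\perp\|^2+\|P_{>k}g\|^2\big)\,dt\lesssim\mathcal R+k^6H^3T .\tag{4.2}$$
*In particular, if $T\ge\max\{1,H^2\}$ and $k\approx T^{-1/4}$, the left side is $\lesssim H\sqrt T$.*

*Proof.* *Step 1: The function $y$.* Hölder's inequality and (3.8) give
$$\|a\|_{L^1}\le\iint|g|^3M\,dx\,dv\lesssim H^{3/4}(y+\mathcal D)^{1/4}.$$
By Bernstein's inequality,
$$\|P_{\le k}a\|^2\lesssim k^3H^{3/2}(y+\mathcal D)^{1/2}\le\eta(y+\mathcal D)+\eta^{-1}k^6H^3 .$$
Apply Lemma 4.1 with $h=|g|^3$ and $\psi=\mathbf 1_{|v|\le V_0}$. By (3.8), $\|h\|^2\lesssim y+\mathcal D$, so
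$$\int_Iy\,dt\le C\eta\int_Iy\,dt+C_\eta\big(\mathcal R+k^6H^3T\big).$$
The left side is finite, and we absorb by taking $\eta$ small. The bound on $g^\perp$ then follows from (3.8).

*Step 2: The high frequencies.* The matrix $\langle\zeta\otimes\zeta\,\mathbf 1_{|v|\le1}\rangle$ is invertible, and $g=W\cdot\zeta+g^\perp$. Hence
$$\|P_{>k}g\|\lesssim\|P_{>k}\langle\zeta\mathbf 1_{|v|\le1}g\rangle\|+\|g^\perp\| .$$
Apply Lemma 4.1 with $h=g$ and absorb again. This proves (4.2). The last assertion follows by inspecting each term, using $\mathfrak d\le H\le\sqrt T$. ∎

## 5. The hydrodynamic frequencies

Repeated indices are summed. Let
$$\mathbb A_j=\langle v_j\,\zeta\otimes\zeta\rangle,\qquad\mathbb B_{jl}=\langle\varphi_j\otimes v_l\zeta\rangle,\qquad\mathbb S(\xi)=i\xi_j\mathbb A_j+\xi_j\xi_l\mathbb B_{jl}.$$
As recalled in Appendix B, system (1.5) is $\partial_t\widehat W_{\rm NSF}+\mathbb S\widehat W_{\rm NSF}=0$, and
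$$|e^{-t\mathbb S(\xi)}|\lesssim\exp\Big(-\frac{c\,|\xi|^2t}{1+|\xi|^2}\Big).\tag{5.1}$$
For $\delta\in\{1,\frac12,\frac14,\dots\}$, let $\|\cdot\|_\delta$ be the $L^2$ norm on the annulus $\{\delta/2<|\xi|\le\delta\}$.

**Lemma 5.1 (The fluid equations with a remainder).** *On each annulus there is a function $Z_\delta(t,\xi)$ such that*
$$\|Z_\delta-\widehat W\|_\delta\lesssim\delta\|g^\perp\|+\delta^3\sqrt H\tag{5.2}$$
*and $\partial_tZ_\delta+\mathbb SZ_\delta=R_\delta$, where*
$$\|R_\delta\|_\delta\lesssim\delta^{3/2}\sqrt{H\mathcal D}+\delta^{5/4}\big(\mathcal D+\sqrt{\mathcal Dy}\big)+\delta^{9/4}y+\delta^{7/2}H+\delta^2\sqrt{\mathcal D}+\delta^3\sqrt H .\tag{5.3}$$

*Proof.* Take $V=(1+|\log\delta|)^{2/3}$ in Lemma 3.3. Then
$$e^{CV}\lesssim\delta^{-1/4},\qquad e^{-V^2/8}\lesssim\delta^3 .$$
For $\psi$ of polynomial growth, the tails $\langle(1-\chi)\psi\hat g\rangle$ and $\langle(1-\chi)\psi\mathcal L\hat g\rangle$ are $O(\delta^3|\hat g|_2)$. For the second one we use that $\nu^{-1}\mathcal L$ is bounded on $L^2(M\,dv)$.

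*Step 1: The equation.* Define
$$Z_\delta=\langle\chi\zeta\hat g\rangle-i\xi_j\langle\chi\varphi_j\hat g\rangle .$$
Since $\varphi_j$ is orthogonal to $\zeta$,
$$Z_\delta=\widehat W-i\xi_j\langle\varphi_j\hat g^\perp\rangle+O(\delta^3|\hat g|_2),\tag{5.4}$$
which gives (5.2). By (3.3),
$$\partial_tZ_\delta=-i\xi_j\langle\chi v_j\zeta\hat g\rangle-\xi_j\xi_l\langle\chi\varphi_jv_l\hat g\rangle+\langle\chi\zeta\hat S\rangle-i\xi_j\langle\chi\varphi_j\hat S\rangle .$$
Remove $\chi$ from the first two terms, and use
$$\langle v_j\zeta\hat g\rangle=\mathbb A_j\widehat W+\langle\varphi_j\mathcal L\hat g\rangle,\qquad\langle\varphi_jv_l\hat g\rangle=\mathbb B_{jl}\widehat W+\langle\varphi_jv_l\hat g^\perp\rangle .$$
Reinsert $\chi$ in $\langle\varphi_j\mathcal L\hat g\rangle$. With (5.4), we obtain
$$R_\delta=\langle\chi\zeta\hat S\rangle-i\xi_j\langle\chi\varphi_j(\hat S+\mathcal L\hat g)\rangle-\xi_j\xi_l\langle\varphi_jv_l\hat g^\perp\rangle-i\xi_j\,\mathbb S\langle\varphi_j\hat g^\perp\rangle+O(\delta^3|\hat g|_2).\tag{5.5}$$

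*Step 2: The bound.* If $|f|\le f_1+f_2$ with $f_1,f_2\ge0$, then
$$\|\hat f\|_\delta\lesssim\delta^{3/2}\|f_1\|_{L^1}+\|f_2\|_{L^2}.$$
Apply this to (3.9), measuring the terms containing $e^{-V^2/8}$ in $L^2$ and the others in $L^1$. The first two terms of (5.5) are then bounded by a constant times
$$\delta^{3/2}\sqrt{H\mathcal D}+\delta^{5/4}(\mathcal D+\sqrt{\mathcal Dy})+\delta^{9/4}y+\delta^3(\sqrt{\mathcal D}+\sqrt y).$$
Lemma 3.2 gives $|g^\perp|_2\lesssim\mathfrak h+\sqrt D$, and $|\mathbb S|\lesssim\delta$ on the annulus. So the next two terms of (5.5) are bounded by a constant times $\delta^2(\delta^{3/2}H+\sqrt{\mathcal D})$. Using (3.8) for $\sqrt y$ and for the last term, we obtain (5.3). ∎

**Proposition 5.2 (Comparison with the fluid semigroup).** *Let $k\le1$ be dyadic, $T\ge1$ and $Y=\int_0^Ty\,dt$. Then*
$$\int_0^T\|P_{\le k}(W-W_{\rm NSF})\|^2dt\lesssim(H+H^2)\sqrt T+(1+H)Y+k^3H^2T+k^2HT,\tag{5.6}$$
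$$\sup_{t\ge0}\|P_{\le k}(W-W_{\rm NSF})(t)\|^2\lesssim(H+H^2)\sqrt k .\tag{5.7}$$

*Proof.* Put $r_\delta=\|\widehat W-\widehat W_{\rm NSF}\|_\delta$. The function $g$ is weakly continuous in time with values in $L^2$, so Duhamel's formula holds at every time. By (5.1) and (5.2), with a smaller $c$,
$$r_\delta(t)\lesssim\delta\|g^\perp(t)\|+\delta^3\sqrt H+\delta\sqrt H\,e^{-c\delta^2t}+\int_0^te^{-c\delta^2(t-s)}\|R_\delta(s)\|_\delta\,ds .$$
Let $m=\min\{T,\delta^{-2}\}$. The first three terms contribute $O(\delta^2(Y+H)+\delta^6HT+\delta^2mH)$ to $\int_0^Tr_\delta^2$, and $O(\delta^2H)$ to $\sup r_\delta^2$.

On $(0,T)$, the kernel $e^{-c\delta^2t}$ has $L^1$ norm and squared $L^2$ norm $O(m)$. On $(0,\infty)$, both are $O(\delta^{-2})$. We apply Young's convolution inequality to each term of (5.3), using
$$\int_0^\infty\mathcal D\le H,\qquad y\lesssim H,\qquad\int_0^T\sqrt{\mathcal Dy}\le\sqrt{HY},\qquad\int_0^Ty^2\lesssim HY .$$
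Up to constants, the contributions are as follows.

| Term of (5.3) | to $\int_0^Tr_\delta^2\,dt$ | to $\sup_tr_\delta^2$ |
|---|---|---|
| $\delta^{3/2}\sqrt{H\mathcal D}$ | $\delta^3m^2H^2$ | $\delta H^2$ |
| $\delta^{5/4}\mathcal D$ | $\delta^{1/2}H^2$ | $\delta^{5/2}H^2$ |
| $\delta^{5/4}\sqrt{\mathcal Dy}$ | $\delta^{1/2}HY$ | $\delta^{1/2}H^2$ |
| $\delta^{9/4}y$ | $\delta^{1/2}HY$ | $\delta^{1/2}H^2$ |
| $\delta^{7/2}H$ | $\delta^3H^2T$ | $\delta^3H^2$ |
| $\delta^2\sqrt{\mathcal D}$ | $\delta^4m^2H$ | $\delta^2H$ |
| $\delta^3\sqrt H$ | $\delta^2HT$ | $\delta^2H$ |

Now sum over dyadic $\delta\le k$. Since
$$\sum_\delta\delta^3m^2\lesssim\sqrt T,\qquad\sum_\delta(\delta^2m+\delta^4m^2)\lesssim\log(2T)\lesssim\sqrt T,$$
we obtain (5.6) and (5.7). ∎

## 6. Proof of Theorems 1.2, 1.3 and 1.4

### 6.1. Proof of Theorem 1.2

By (3.8) and (5.1), $\|g-g_{\rm NSF}\|^2\lesssim H$. This proves (1.6) when $T\le\max\{1,H^2\}$.

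For larger $T$, choose a dyadic $k\approx T^{-1/4}$ and write
$$\|g-g_{\rm NSF}\|^2\lesssim\|P_{\le k}(W-W_{\rm NSF})\|^2+\|g^\perp\|^2+\|P_{>k}g\|^2+\|P_{>k}W_{\rm NSF}\|^2 .$$
Proposition 4.2 bounds $Y$, and the time integrals of the two middle terms, by $CH\sqrt T$. By (5.1), the last term has integral $O(H/k^2)=O(H\sqrt T)$. By (5.6), the first term has integral $O((H+H^2)\sqrt T)$. This proves (1.6). ∎

### 6.2. Proof of Theorem 1.3

*Step 1: Convergence of $g$.* Lemmas 3.1 and 3.2 give $\int\langle|gS|\rangle\,dx\lesssim\mathcal D+\sqrt{H\mathcal D}$. Integrate the equation for $g^2$ along free trajectories, and then in $(x,v)$. For $s\in I=[t-T,t]$, this yields
$$\|g(t)\|^2\le\|g(s)\|^2+C\big(\mathfrak d+\sqrt{\mathfrak dHT}\big).$$
By (5.7),
$$\|g(s)\|^2\lesssim\|W_{\rm NSF}(s)\|^2+(H+H^2)\sqrt k+\|g^\perp(s)\|^2+\|P_{>k}g(s)\|^2 .$$
Average over $s\in I$ and apply (4.2). Let $t\to\infty$ with $T$ and $k$ fixed. Then $\mathfrak d\to0$ by (1.4), and $\|W_{\rm NSF}(s)\|\to0$ by (5.1) and dominated convergence. Hence
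$$\limsup_{t\to\infty}\|g(t)\|^2\lesssim(H+H^2)\sqrt k+\frac H{kT}+k^6H^3 .$$
Letting $T\to\infty$ and then $k\to0$ gives $\|g(t)\|\to0$.

*Step 2: Removing the truncation.* For $K\ge e^2$, distinguish the cases $G\le K$ and $G>K$. This gives
$$\iint(\sqrt F-\sqrt M)^2\,dx\,dv\lesssim K\|g\|^2+\frac H{\log K}.\tag{6.1}$$
Letting $t\to\infty$ and then $K\to\infty$ proves part (1).

*Step 3: Rates.* Since $|g|\lesssim\min\{1,|G-1|\}$, Hölder's inequality in $v$ gives
$$\int|W(0)|^{3/2}dx\lesssim\iint|g(0)|^{3/2}M\,dx\,dv\lesssim\|F_{\rm in}-M\|_{L^1}.$$
By the Hausdorff–Young inequality and (5.1),
$$\|W_{\rm NSF}(t)\|^2\lesssim t^{-1/2}\|F_{\rm in}-M\|_{L^1}^{4/3}+e^{-ct}H .$$
Theorem 1.2 now gives the first bound in part (2). The second follows from (6.1) with $K=e^2T^{1/4}$. ∎

### 6.3. Proof of Theorem 1.4

The unscaled solution has $H\le E/\varepsilon$, and
$$\int_0^T\|g^\varepsilon-g^\varepsilon_{\rm NSF}\|^2dt=\varepsilon^3\int_0^{T/\varepsilon^2}\|g-g_{\rm NSF}\|^2dt .$$
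So (1.7) follows from (1.6). We turn to part (2), where constants may depend on $E$ and $\mathcal O$.

*Step 1: Compactness on bounded time intervals.* Fix $T\ge\max\{1,E^2\}$ and $K\ge1$, and write $W^\varepsilon=\langle\zeta g^\varepsilon\rangle$. Applying (4.2) with $k=K\varepsilon$ on $[0,T/\varepsilon^2]$ gives
$$\limsup_{\varepsilon\to0}\int_0^T\big(\|(g^\varepsilon)^\perp\|^2+\|P_{>K}g^\varepsilon\|^2\big)dt\le CK^{-2}.$$
Bernstein's inequality gives $|P_{\le1/K}W^\varepsilon|\le CK^{-3/2}$. It therefore suffices to prove compactness, in $L^2((0,T)\times\mathcal O)$, of the part of $W^\varepsilon$ with frequencies $1/K<|\xi|\le K$.

By (5.2), this part differs by $O(\varepsilon)$ in $L^\infty_tL^2_x$ from the function $Z^\varepsilon$ obtained by rescaling the $Z_\delta$ and restricting to these frequencies. By Lemma 5.1,
$$\partial_tZ^\varepsilon+\varepsilon^{-1}\mathbb A_j\partial_jZ^\varepsilon=N^\varepsilon,$$
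where $N^\varepsilon$ collects the viscous term and the remainder.

In (5.3) we now have $\delta\approx\varepsilon$ and $H=O(\varepsilon^{-1})$, while Proposition 4.2 gives $Y=O(\varepsilon^{-2})$. Hence, for every interval $J\subset[0,T]$,
$$\int_J\|N^\varepsilon\|\,dt\le C_{K,T}\big(|J|^{1/2}+\varepsilon^{1/4}\big).$$

The symmetric matrix $\xi_j\mathbb A_j$ has eigenvalues $0$ and $\pm c_s|\xi|$, with $c_s=\sqrt{5/3}$. The component of $Z^\varepsilon$ in its kernel is bounded in $L^2$, band-limited, and equicontinuous in time up to $o(1)$. It is therefore relatively compact in $L^2((0,T)\times\mathcal O)$.

The two acoustic components vanish locally by dispersion, as in [DG]. Indeed, for $f$ with frequencies in $\{|\xi|\le K\}$, polar coordinates and Plancherel's theorem in time give
$$\sup_x\int_{\mathbb R}\big|e^{\pm ic_st\sqrt{-\Delta}/\varepsilon}f(x)\big|^2dt\le C\varepsilon K^2\|f\|^2 .$$
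By Duhamel's formula, these components are $O(\sqrt\varepsilon)$ in $L^2((0,T)\times\mathcal O)$. A diagonal subsequence of $g^\varepsilon$ thus converges, in $L^2_{\rm loc}(dt\,dx;L^2(M\,dv))$, to a function $f$.

*Step 2: Identification of the limit.* The inequality $|G-1-g|\lesssim G\log G-G+1$ shows that
$$\frac{F^\varepsilon-M}{\varepsilon M}-g^\varepsilon=O(\varepsilon)\quad\text{in }L^\infty_tL^1(M\,dx\,dv).$$
The theorem of Golse and Saint-Raymond [GS3] states that, under the entropy bound $O(\varepsilon^2)$, every weak limit point of $(F^\varepsilon-M)/(\varepsilon M)$ has the form $u\cdot v+\theta(|v|^2-5)/2$, with $(u,\theta)$ a global weak solution of (1.3). So $f$ has this form.

*Step 3: Large times.* By (5.1), the rescaled fluid semigroup is bounded by $C\exp(-c\min\{1,|\xi|^2\}t)$, uniformly in $\varepsilon\le1$. Estimate the frequencies $|\xi|\le1$ in $L^\infty_x$ and the others in $L^2_x$. This gives
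$$\int_{\mathcal O}|g^\varepsilon_{\rm NSF}(t)|_2^2\,dx\le C(1+t)^{-3/2}.$$
Together with (1.7), it yields
$$\int_0^T\!\!\int_{\mathcal O}|g^\varepsilon|_2^2\,dx\,dt\le C\sqrt T\qquad(T\ge1),$$
uniformly in $\varepsilon$, and $f$ inherits this bound. In part (2), the supremum over $T\ge T_0$ is therefore $O(T_0^{1/2-\alpha})$. The supremum over $1\le T\le T_0$ tends to zero by Step 1. Letting $T_0\to\infty$ concludes the proof. ∎

## Appendix A. About properties (L1)–(L4)

Property (L1) is elementary. Properties (L2) and (L3) are due to Hilbert and Grad [G]; see also [GS2]. Property (L4) can be found in [GS2], and we recall an argument.

Let $\phi$ be a component of $\varphi_j$, and put $w_0=e^{|v|^2/4}$ and $w_1=1+|v|^4$. Then $\nu|\phi|\le\mathcal K|\phi|+Cw_1$. Grad's kernel estimates state that $\mathcal K$ maps $L^2(M\,dv)$ into $w_0L^\infty$, and that $\mathcal Kw_0\lesssim w_0/(1+|v|)$. Hence $\phi$ is locally bounded and $\phi=o(w_0)$ at infinity.

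As $|v|\to\infty$, the ratio $\mathcal Kw_1/(\nu w_1)$ tends to the $b$-weighted angular average of $\cos^4(\vartheta/2)+\sin^4(\vartheta/2)$, which is smaller than $1$. So there are $R,c>0$ such that
$$\mathcal Kw_1\le(1-c)\nu w_1,\qquad\mathcal Kw_0\le\nu w_0\qquad(|v|\ge R).$$
For $\tau>0$, the finite number $C_\tau=\sup(|\phi|-\tau w_0)_+/w_1$ then satisfies
$$C_\tau\le\max\Big\{\sup_{|v|\le R}|\phi|,\ (1-c)C_\tau+C\Big\}.$$
Thus $C_\tau$ is bounded independently of $\tau$, and $|\phi|\lesssim w_1$.

## Appendix B. Properties of the linearized fluid system

With the Burnett functions $\mathbf A=v\otimes v-\frac13|v|^2\,\mathrm{Id}$ and $\mathbf B=\frac12v(|v|^2-5)$, the transport coefficients are
$$\kappa_{\rm inc}=\tfrac1{10}\langle\mathbf A:\mathcal L^{-1}\mathbf A\rangle,\qquad\kappa_{\rm Bou}=\tfrac2{15}\langle\mathbf B\cdot\mathcal L^{-1}\mathbf B\rangle .$$
The components of $(v_j\zeta)^\perp$ are $0$, the entries $\mathbf A_{jl}$, and $\sqrt{2/3}\,\mathbf B_j$. By the isotropy of $\mathcal L$, the symbol $\mathbb S$ is therefore that of (1.5) in the variables $(\varrho,u,\sqrt{3/2}\,\theta)$. This is the usual Chapman–Enskog computation [BGL].

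Estimate (5.1) is classical [UKS]. To prove it, let
$$e=|\hat\varrho|^2+|\hat u|^2+\tfrac32|\hat\theta|^2,\qquad J=\operatorname{Re}\big(i\xi\hat\varrho\cdot\overline{\hat u}\big).$$
System (1.5) gives
$$\dot e\le-c|\xi|^2(|\hat u|^2+|\hat\theta|^2),\qquad\dot J\le-\tfrac12|\xi|^2|\hat\varrho|^2+C|\xi|^2(1+|\xi|^2)(|\hat u|^2+|\hat\theta|^2).$$
For small $\eta>0$, the quantity $e+\eta J/(1+|\xi|^2)$ is equivalent to $e$ and decays at a rate $c'|\xi|^2/(1+|\xi|^2)$. This proves (5.1).
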